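\documentclass[10pt,reqno]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem*{theorem*}{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{notation}[equation]{Notation}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\qgr}{qgr}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Tot}{Tot}
\renewcommand{\H}{\mathrm H}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
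\newcommand{\m}{\mathfrak m}
\setenumerate[0]{label=(\textit{\roman*}),font=\rm}

\begin{document}
\title{A Hilbert basis theorem for noncommutative deformations and applications to geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $X$ be a smooth complex projective variety with $\H^1(X,\cO_X)=\H^2(X,\cO_X)=0$, for example a Fano variety. We show that all formal deformations of the Abelian category $\Coh(X)$ come from a parameter scheme of finite type. The very general point of each component of this scheme gives a noncommutative projective variety over $\C$. Its coordinate ring is strongly Noetherian and its semistable objects form bounded families. In particular, every Poisson structure on $X$ is tangent to an algebraic curve of such varieties. The main tool is a basis theorem: a graded algebra over a local ring is strongly Noetherian as soon as its closed fibre is. It also proves the Noetherian conjecture of Artin and Schelter at the very general point of every component of moduli through a polynomial ring.
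\end{abstract}

\tableofcontents

\section{Introduction}

Algebraically, a noncommutative instanton is a stable object in a deformation of the category $\Coh(X)$ of coherent sheaves. With such objects in mind, S.~Barmeier and Y.~Fr\'egier \cite{BF} gave an explicit obstruction calculus for deformations of $\Coh(X)$, building on the work of W.~Lowen and M.~Van den Bergh \cite{LV1,LV2}. Like Kontsevich's quantization \cite{K1,K2}, this calculus produces categories over rings of formal power series. For questions of moduli one wants more: a variety of parameters, and at its complex points categories which are as finite as $\Coh(X)$ itself. Our aim is to provide both for a large class of projective varieties.

The basic finiteness property is that the deformed homogeneous coordinate ring be Noetherian. Over a complete local base $R$ this follows from Nakayama's lemma, and it passes to the fraction field of $R$, see \cite{K2,VdB1,VdB2}. That field is not algebraically closed, however, and the Noetherian property can be lost under field extension \cite{RS}. M.~Artin, L.~Small and J.~Zhang \cite{ASZ} call an algebra {\it strongly Noetherian} if it stays Noetherian after tensoring with any commutative Noetherian ring. This is the hypothesis under which Hilbert schemes are known to be projective \cite{AZ2}. D.~Rogalski \cite{Ro} showed that it can fail for the very general member of a natural family of Noetherian graded domains.

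For algebras over $\C$ these properties have usually been established one family at a time, by means of normal elements, Ore extensions or an explicit commutative curve. Examples are the three-dimensional regular algebras \cite{ATV}, the Sklyanin algebras \cite{TV}, noncommutative surfaces \cite{VdB1,Ra}, and more recently \cite{CN,LO}. The expectation that all regular algebras in the sense of Artin and Schelter \cite{AS} are Noetherian is a long-standing conjecture.

In this paper we give an argument which needs no knowledge of the relations of the deformed algebra. We work with $\Z$-algebras, because a deformation of $\Coh(X)$ need not carry a twisting functor (see \S\ref{coordinate}).

\begin{theorem*}
Let $X$ be a smooth connected complex projective variety of dimension $n\geq1$ with $\H^1(X,\cO_X)=\H^2(X,\cO_X)=0$. There are a pointed affine scheme $(S,s_0)$ of finite type over $\C$ and a $\Z$-algebra $A$ over the henselization of $\cO_{S,s_0}$ with the following properties.
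\begin{enumerate}
\item Every formal deformation of $\Coh(X)$ is induced from $A$.
\item Every geometric fibre of $A$ is a strongly Noetherian domain with the Hilbert function of $X$. The very general complex point of each component of $S$ through $s_0$ gives such a fibre.
\item In the category of coherent sheaves of such a fibre, all $\Ext^i$ are finite-dimensional and vanish for $i>n$. The slope semistable objects with a given Hilbert polynomial are bounded.
\end{enumerate}
\end{theorem*}

Here {\it very general} means outside a countable union of proper closed subvarieties. The cohomological hypothesis is the one considered by Kontsevich in \cite{K2}, and it holds for all rationally connected varieties. Parts ({\it i}) and ({\it ii}) are proved in \S\ref{algebraization} and part ({\it iii}) in \S\ref{applications}.

The central step is Theorem \ref{basis}, which holds in any characteristic and without flatness. It says that over a local ring, strong Noetherianity passes from the closed fibre to the whole algebra. Hence one strongly Noetherian member in an irreducible family of graded algebras makes the very general member strongly Noetherian (Corollary \ref{family}). We are not aware of this statement in the literature.

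Several ingredients are classical. Lifting graded properties by Nakayama's lemma goes back at least to \cite{ATV}, and generic flatness for strongly Noetherian algebras is due to \cite{ASZ}. The use of ultraproducts for uniform bounds follows van den Dries and Schmidt \cite{DS}. Finite determinacy of graded deformations appears in \cite{PP,BN}. Appendix \ref{langton} adapts an argument of Langton \cite{La} in the form given in \cite{HL}.

\section{The coordinate ring of a deformation}\label{coordinate}

\begin{definition}
A {\it $\Z$-algebra} $A$ over a commutative ring $R$ consists of finitely generated $R$-modules $A_{ij}$ for $i\leq j$, with $A_{ii}=R$, and associative unital $R$-bilinear products $A_{ij}\times A_{jl}\to A_{il}$. A (right) {\it module} is a sum $M=\bigoplus_j M_j$ with an action $M_i\times A_{ij}\to M_j$.

Put $P_i=\bigoplus_{j\geq i}A_{ij}$. A module is {\it cyclic} if it is a quotient of some $P_i$, and {\it finitely generated} if it is a quotient of a finite sum of them. We call $A$ {\it right Noetherian} if every $P_i$ is Noetherian. We call it {\it Noetherian} if this also holds for the opposite algebra $A^{\mathrm{op}}_{ij}=A_{-j,-i}$. It is {\it strongly Noetherian} if $A_C=A\otimes_RC$ is Noetherian for every commutative Noetherian $R$-algebra $C$.
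\end{definition}

For Noetherian $A$, the category of {\it coherent sheaves} $\qgr A$ is the quotient of the finitely generated modules by those with only finitely many nonzero components. A connected graded algebra $B$ is regarded as the $\Z$-algebra $B_{ij}=B_{j-i}$. Its modules are then the graded $B$-modules, and the above notions have their usual meaning \cite{AZ1,ASZ}.

\subsection{Deformations of $\Coh(X)$}

Let $X$ be a smooth connected complex projective variety of positive dimension with $\H^2(X,\cO_X)=0$. Deformations of $\Coh(X)$ are described by twisted deformations of the structure sheaf \cite{LV1,Lo}. The obstructions to removing the twist lie in $\H^2(X,\cO_X)$, so we may use the following definition.

\begin{definition}
Let $(R,\m)$ be a complete Noetherian local $\C$-algebra with residue field $\C$. A {\it formal deformation} over $R$ is a compatible system of sheaves $\cO_e$ of flat associative $R/\m^e$-algebras on $X$, for $e\geq1$, with $\cO_1=\cO_X$.
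\end{definition}

Every Poisson structure on $X$ is the first-order commutator of a formal deformation over $\C[[\hbar]]$, by \cite{K2,Ye}.

\begin{notation}\label{ample}
Fix a very ample line bundle $L$ such that $\H^q(X,L^m)=0$ for all $q,m\geq1$ and such that $B=\bigoplus_{m\geq0}\H^0(X,L^m)$ is generated in degree $1$. A {\it deformation of $B$} over a local ring $R$ with residue field $\C$ is a $\Z$-algebra $A$ with free components, together with an isomorphism $A\otimes_R\C\simeq B$.
\end{notation}

The next construction is standard, see \cite{DL,VdB1}.

\begin{proposition}\label{zalgebra}
Every formal deformation over $R$ gives rise to a deformation $A$ of $B$ over $R$.
\end{proposition}

\begin{proof}
The kernel of $\cO_{e+1}^\times\to\cO_e^\times$ is central and isomorphic to $\cO_X\otimes\m^e/\m^{e+1}$. Since $\H^2(X,\cO_X)=0$, each $L^i$ lifts to a compatible system of locally free right $\cO_e$-modules $L_{i,e}$ of rank $1$.

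For $i<j$ the sheaf $\mathcal H=\mathcal Hom(L_{-j,e},L_{-i,e})$ is flat over $R/\m^e$ and reduces to $L^{j-i}$. As $\H^1(X,L^{j-i})=0$, the functor $N\mapsto\H^0(X,\mathcal H\otimes N)$ is exact on finite $R/\m^e$-modules. So $\H^0(X,\mathcal H)$ is free and compatible with base change. Let $A_{ij}$ be the limit of these modules over $e$, with composition as product.
\end{proof}

The $L_{i,e}$ form an ample sequence, so $\qgr(A/\m^eA)$ is the category of coherent $\cO_e$-modules \cite{DL,VdB1}. We call $A$ the {\it coordinate ring} of the deformation.

\section{A basis theorem via specialization}\label{basissection}

Throughout this section $R$ is a local ring with residue field $k$, and $B$ is any connected graded strongly Noetherian $k$-algebra. For example, $B$ may be commutative and finitely generated.

\begin{theorem}\label{basis}
Let $A$ be a $\Z$-algebra over $R$ with $A\otimes_Rk\simeq B$. Then $A$ is strongly Noetherian.
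\end{theorem}

By symmetry it suffices to treat right modules, and after renumbering it suffices to treat quotients of $P_0$. We first deal with fields. The {\it Hilbert function} of a module $M$ over a field is $j\mapsto\dim M_j$.

\begin{lemma}\label{fields}
Let $K$ be a field which is an $R$-algebra.
\begin{enumerate}
\item There is a field extension $\kappa$ of $k$ such that every quotient of $P_0\otimes K$ has the Hilbert function of a graded quotient of $B_\kappa$.
\item $A_K$ is right Noetherian.
\end{enumerate}
\end{lemma}

\begin{proof}
The image of $R$ in $K$ is a local ring, so it is dominated by a valuation ring $V$ of $K$. Let $\kappa$ be the residue field of $V$. Then $A\otimes_R\kappa=B_\kappa$.

Given a quotient $M$ of $P_0\otimes K$, let $\cM$ be the image of $P_0\otimes V$ in $M$. Each $\cM_j$ is finitely generated and torsion free over $V$, hence free of rank $\dim M_j$. Thus $\overline M=\cM\otimes_V\kappa$ is a quotient of $B_\kappa$ with the same Hilbert function as $M$.

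An ascending chain of submodules of $P_0\otimes K$ gives surjections $M^1\to M^2\to\dotsb$, and hence surjections $\overline M{}^1\to\overline M{}^2\to\dotsb$. These are eventually isomorphisms because $B_\kappa$ is Noetherian. So the Hilbert functions of the $M^i$ stabilize, and so does the chain.
\end{proof}

To pass from fields to rings we need a bound which is uniform in $\kappa$. We use the following result \cite[Thm.\ 0.1]{ASZ}: if $D$ is a finitely generated commutative $k$-domain, then every finitely generated $B_D$-module becomes $D$-flat after inverting a nonzero element of $D$. For commutative $B$ this is Grothendieck's generic freeness.

\begin{lemma}\label{persistence}
For every function $h\colon\mathbb N\to\mathbb N$ there is an integer $m_0$ with the following property. If $\kappa$ is any field extension of $k$, and the Hilbert function of a graded quotient of $B_\kappa$ agrees with $h$ in degrees $\leq m_0$, then it is at most $h$ in all degrees.
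\end{lemma}

\begin{proof}
Suppose not. For every $m$ choose a field $\kappa_m$ and a graded right ideal $I^m\subset B_{\kappa_m}$ whose quotient has Hilbert function equal to $h$ in degrees $\leq m$ and larger than $h$ in some degree.

Let $\kappa$ be a nonprincipal ultraproduct of the $\kappa_m$. Since $B_j$ is finite-dimensional, the ultraproduct of the subspaces $I^m_j$ is a subspace $I_j\subset B_j\otimes\kappa$ of codimension $h(j)$. The sum $I=\bigoplus_jI_j$ is a right ideal of $B_\kappa$, so it has finitely many homogeneous generators $f_1,\dotsc,f_r$.

Let $D\subset\kappa$ be a finitely generated $k$-subalgebra containing their coefficients, and put $M=B_D/\sum_if_iB_D$. After inverting an element of $D$ we may assume that $M$ is flat over $D$. Then $M_j$ is projective of rank $h(j)$ for every $j$.

Represent a finite set of generators of $D$ by sequences in $\prod_m\kappa_m$. As $D$ is finitely presented, for almost all $m$ these sequences define a homomorphism $\phi_m\colon D\to\kappa_m$ with $\phi_m(f_i)\in I^m$ for all $i$. For such $m$, the module $B_{\kappa_m}/I^m$ is a quotient of $M\otimes_D\kappa_m$, whose Hilbert function is $h$. This contradicts the choice of $I^m$.
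\end{proof}

\begin{proposition}\label{genericflat}
Let $C$ be a commutative domain which is an $R$-algebra, and let $M$ be a finitely generated $A_C$-module. There is a nonzero $f\in C$ such that $M_j[f^{-1}]$ is projective over $C[f^{-1}]$ for all $j$.
\end{proposition}

\begin{proof}
Filtering $M$ by cyclic modules, we may assume that it is a quotient of $P_0\otimes C$. Let $h$ be the Hilbert function of $M\otimes\Frac C$ and take $m_0$ from Lemma \ref{persistence}. Choose $f\neq0$ such that $M_j[f^{-1}]$ is free for the finitely many $j\leq m_0$.

Let $h'$ be the Hilbert function of the fibre of $M$ at a prime of $C[f^{-1}]$. It agrees with $h$ in degrees $\leq m_0$. By Lemma \ref{fields}, it is the Hilbert function of a quotient of some $B_\kappa$, so $h'\leq h$ by Lemma \ref{persistence}. On the other hand $h'\geq h$ by semicontinuity. Hence every $M_j[f^{-1}]$ has constant fibre dimension over a reduced ring, and is therefore projective.
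\end{proof}

\begin{proof}[Proof of Theorem \ref{basis}]
Suppose that $P=P_0\otimes C$ is not Noetherian for some Noetherian $R$-algebra $C$. By Noetherian induction we may assume that $P/fP$ is Noetherian for all nonzero $f\in C$. Then $C$ is a domain. Indeed, if $fg=0$ with $f,g\neq0$, then $P$ is an extension of $P/fP$ by a quotient of $P/gP$.

Let $N\subset P$ be a submodule and $K=\Frac C$. By Lemma \ref{fields} there is a finitely generated submodule $N'\subset N$ with $N'\otimes K=N\otimes K$. Put $M=P/N'$ and let $T\subset M$ be its $C$-torsion submodule. Then $N/N'\subset T$, so it suffices to show that $T$ is Noetherian.

Take $f$ from Proposition \ref{genericflat}. Then $T$ is the union of the kernels $T_e$ of $f^e$ on $M$. The images of the $T_e$ in the Noetherian module $M/fM$ stabilize, say at $e$. Since $T\cap fM=fT$, this gives
\[
T=T_e+fT .
\]
Each component of $T/T_e$ is thus equal to its multiple by $f$. It is also a finitely generated $C$-module killed by a power of $f$, so it vanishes. Therefore $f^eT=0$ and $T\cap f^eM=f^eT=0$. So $T$ embeds in the Noetherian module $M/f^eM$. Hence $N$ is finitely generated, a contradiction.
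\end{proof}

\begin{corollary}\label{formal}
If $\H^2(X,\cO_X)=0$, the coordinate ring $A$ of any formal deformation of $\Coh(X)$ is strongly Noetherian. For every field $K$ over the base ring, $A_K$ is a strongly Noetherian domain.
\end{corollary}

\begin{proof}
Only the absence of zero divisors remains to be shown. Let $V$ and $\kappa$ be as in Lemma \ref{fields}. Nonzero elements of $A_{ij}\otimes K$ and $A_{jl}\otimes K$ can be rescaled to elements of $A_V$ with nonzero reductions. Their product is then nonzero, because $B_\kappa$ is a domain.
\end{proof}

The same proof applies to any deformation of $B$ in the sense of Notation \ref{ample}, whether or not its base is complete.

\section{An algebraic family containing all deformations}\label{algebraization}

Now assume that $\H^1(X,\cO_X)=\H^2(X,\cO_X)=0$, and let $B$ be as in Notation \ref{ample}. We show that a deformation of $B$ is determined by a finite-dimensional algebra. Write the minimal free resolution of the trivial module as
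\begin{equation}\label{resolution}
\dotsb\to B\otimes W_3\to B\otimes W_2\to B\otimes W_1\to B\to\C ,
\end{equation}
and fix $N$ such that $W_1,\dotsc,W_4$ lie in degrees $\leq N$.

\begin{definition}
The {\it window} $A_{[a,b]}$ of a $\Z$-algebra $A$ is the algebra $\bigoplus_{a\leq i\leq j\leq b}A_{ij}$.
\end{definition}

To extend a window from $[a,b]$ to $[a,b+1]$ is the same as to give the left module $\bigoplus_{a\leq i\leq b}A_{i,b+1}$ over $A_{[a,b]}$. Let $\Lambda=B_{[a,b]}$ and let $M$ be this module for $A=B$.

\begin{lemma}\label{rigid}
If $b-a\geq N$, then $\Ext^1_\Lambda(M,M)=\Ext^2_\Lambda(M,M)=0$.
\end{lemma}

\begin{proof}
Put $l=b+1-a$. Left $\Lambda$-modules are graded $B$-modules concentrated in degrees $1,\dotsc,l$, and $M=B_{\geq1}/B_{>l}$. The terms $B\otimes W_{i+1}$ of \eqref{resolution} resolve $B_{\geq1}$. Dividing them by their parts of degree $>l$ gives a projective resolution of $M$ over $\Lambda$. By the choice of $N$ we obtain
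\[
\Ext^i_\Lambda(M,M)\simeq\Ext^{i+1}_B(\C,B)_0\qquad\text{for }i=1,2 .
\]

Consider the spectral sequence
\[
\Ext^p_B(\C,\H^q_+(B))_0\Rightarrow\Ext_B^{p+q}(\C,B)_0 ,
\]
where $\H_+^q$ is local cohomology at $B_{\geq1}$. By \eqref{resolution}, the left-hand side involves only components of $\H^q_+(B)$ of degree $m\geq0$. We have $\H^0_+(B)=\H^1_+(B)=0$, and $\H^q_+(B)_m=\H^{q-1}(X,L^m)$ for $q\geq2$. For $q=2,3$ these groups vanish, by hypothesis if $m=0$ and by the choice of $L$ if $m>0$. Hence $\Ext^j_B(\C,B)_0=0$ for $j\leq3$.
\end{proof}

Let $S$ be the affine scheme of associative multiplications on the vector spaces $B_{ij}$, $0\leq i\leq j\leq N$, with the given units. It is of finite type and carries a universal window $\cA$. Let $s_0\in S$ be the point $B_{[0,N]}$ and let $R^{\mathrm h}$ be the henselization of $\cO_{S,s_0}$.

\begin{theorem}\label{universal}
The window $\cA\otimes R^{\mathrm h}$ extends to a deformation $A$ of $B$ over $R^{\mathrm h}$, and $A$ is strongly Noetherian. Every deformation of $B$ over a complete Noetherian local $\C$-algebra $R$ with residue field $\C$ is isomorphic to $A\otimes_{R^{\mathrm h}}R$ for some local homomorphism $R^{\mathrm h}\to R$.
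\end{theorem}

\begin{proof}
Suppose that a free deformation of $\Lambda=B_{[a,b]}$ over $R^{\mathrm h}$ has been constructed, where $b-a\geq N$. The module structures over it on $M\otimes R^{\mathrm h}$, compatible with the idempotents, form an affine scheme of finite type over $R^{\mathrm h}$.

The obstruction to lifting such a structure along a small extension of Artinian $R^{\mathrm h}$-algebras lies in a sum of copies of $\Ext^2_\Lambda(M,M)$. By Lemma \ref{rigid} the scheme is therefore smooth over $R^{\mathrm h}$ at the point $M$. Hensel's lemma gives a section through this point, which extends the window to $[a,b+1]$. By symmetry it also extends to $[a-1,b]$. Alternating these two steps produces $A$, which is strongly Noetherian by Theorem \ref{basis}.

Let $A'$ be a deformation over $R$. A choice of bases in $A'_{[0,N]}$ gives a morphism $\Spec R\to S$ centred at $s_0$, and hence a homomorphism $R^{\mathrm h}\to R$. The algebras $A'$ and $A\otimes R$ have the same window $[0,N]$.

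Since $\Ext^1_\Lambda(M,M)=0$ and $R$ is complete, any two free lifts of $M$ over the same deformation of $\Lambda$ are isomorphic, by an isomorphism reducing to the identity. So an isomorphism of windows extends one step at a time to an isomorphism $A'\simeq A\otimes R$.
\end{proof}

Together with Proposition \ref{zalgebra}, this proves part ({\it i}) of the main theorem.

\subsection{Complex fibres}

The following lemma transfers statements about fields over $R^{\mathrm h}$ to very general complex points.

\begin{lemma}\label{verygeneral}
Let $(S,s_0)$ be any pointed affine scheme of finite type over $\C$, and let $R^{\mathrm h}$ be the henselization of $\cO_{S,s_0}$. Let $\cA$ be a window or a graded algebra over $\cO(S)$ with finitely generated components. Let $S_1$ be an irreducible component of $S$ through $s_0$. For very general $s\in S_1$ there is a ring homomorphism $R^{\mathrm h}\to\C$, in general not $\C$-linear, along which $\cA\otimes R^{\mathrm h}$ pulls back to the fibre $\cA_s$.
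\end{lemma}

\begin{proof}
All the data are defined over a countable algebraically closed subfield $k_0\subset\C$. Let $s$ lie outside the countably many proper closed subvarieties of $S_1$ defined over $k_0$. Then $s$ gives an embedding $k_0(S_1)\to\C$.

Let $K$ be an algebraic closure of $\C(S_1)$. The homomorphism $\cO_{S,s_0}\to K$ extends to $R^{\mathrm h}$, since $R^{\mathrm h}$ is faithfully flat and ind-\'etale over $\cO_{S,s_0}$. Both $K$ and $\C$ are algebraically closed and have the same uncountable transcendence degree over $k_0(S_1)$. So they are isomorphic over $k_0(S_1)$, and the composite $R^{\mathrm h}\to K\simeq\C$ has the required property.
\end{proof}

Thus, for very general $s$, the finite-dimensional algebra $\cA_s$ is a window of a geometric fibre of $A$. By the proof of Corollary \ref{formal}, this fibre is a strongly Noetherian domain over $\C$. This proves part ({\it ii}).

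\begin{corollary}\label{poisson}
For every Poisson structure $\pi$ on $X$ there are a smooth pointed curve $(T,0)$ and a morphism $(T,0)\to(S,s_0)$ whose first-order deformation has commutator $\pi$. For all but countably many $t\in T$, the algebra $\cA_t$ is a window of a strongly Noetherian $\Z$-algebra over $\C$ with the Hilbert function of $X$.
\end{corollary}

\begin{proof}
A quantization of $\pi$ gives an arc $\Spec\C[[\hbar]]\to S$. By Artin approximation \cite{Ar}, it agrees modulo $\hbar^2$ with a morphism from a connected affine \'etale neighbourhood $T$ of $0\in\mathbb A^1$. Pull $A$ back to the henselization of $\cO_{T,0}$ and apply Lemma \ref{verygeneral} to $T$.
\end{proof}

\subsection{Graded algebras}

For graded algebras no henselization is needed, and the closed fibre may be noncommutative.

\begin{corollary}\label{family}
Let $\cA$ be a connected graded algebra with finitely generated components over an irreducible affine complex variety. If one closed fibre of $\cA$ is strongly Noetherian, then so is the very general closed fibre.
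\end{corollary}

\begin{proof}
Combine Theorem \ref{basis} and Lemma \ref{verygeneral}.
\end{proof}

We recall why flatness is a finite condition here, {\it cf.}\ \cite{PP,BN}. Let $B$ be any Noetherian connected graded $k$-algebra generated in degree $1$, with minimal resolution as in \eqref{resolution}. Suppose that $W_1,W_2,W_3$ lie in degrees $\leq N$.

\begin{lemma}\label{flat}
Let $R$ be a local ring with residue field $k$. Let $A=R\langle W_1\rangle/I$ be graded, with $I$ generated in degrees $\leq N$ and $A\otimes k=B$. If $A_m$ is free for $m\leq N$, then it is free for all $m$.
\end{lemma}

\begin{proof}
Freeness in degrees $\leq N$ allows us to lift the beginning of \eqref{resolution} to a complex
\[
A\otimes W_3\xrightarrow{d_3}A\otimes W_2\xrightarrow{d_2}A\otimes W_1\xrightarrow{d_1}A .
\]
By Nakayama's lemma, it is exact at $A\otimes W_1$ in degrees $\leq N$. The left module $\ker d_1=I/IW_1$ is generated in these degrees. So $A_m$ is the cokernel of $d_2$ in degree $m$ for all $m\geq1$.

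Assume that $A_j$ is free for $j<m$. In degree $m$, the maps $d_3,d_2$ then form a complex of finite free $R$-modules whose reduction is exact in the middle. The cokernel of $d_2$ in such a complex is free.
\end{proof}

\section{Applications to geometry}\label{applications}

\paragraph{Projective spaces.}
Recall that a connected graded algebra $B$ over $\C$ is {\it Artin--Schelter regular} if it has finite global dimension $d$ and polynomial growth, and if $\Ext^i_B(\C,B)$ is zero for $i\neq d$ and one-dimensional for $i=d$.

Suppose that $B$ is such an algebra, strongly Noetherian and generated in degree $1$. Let $S_B$ be the scheme of graded algebra structures on $B_{\leq N}$, with $N$ as in Lemma \ref{flat}. Near the point $B$ these structures are generated in degree $1$. Imposing their relations of degree $\leq N$ on the free algebra gives a family $\cA$ of finitely presented graded algebras.

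\begin{theorem}\label{regular}
On every irreducible component of $S_B$ through $B$, the very general member of $\cA$ is strongly Noetherian and Artin--Schelter regular, with the same global dimension and Hilbert series as $B$. If $B$ is a domain, so is this member.

In particular, every quadratic Poisson bracket on $\C[x_0,\dotsc,x_n]$ is the first-order commutator of a family of graded algebras over a smooth curve in which all but countably many members are strongly Noetherian regular domains with Hilbert series $(1-t)^{-n-1}$.
\end{theorem}

\begin{proof}
Let $A$ be the restriction of $\cA$ to the local ring $R$ of $S_B$ at $B$. Its components are free by Lemma \ref{flat}, and it is strongly Noetherian by Theorem \ref{basis}.

By Nakayama's lemma, the minimal resolution of $\C$ over $B$ lifts to a free resolution of $R$ over $A$ of length $d$. The reduction of the dual complex has cohomology $\C$ in degree $d$ and none elsewhere. So the dual complex has cohomology $R$ in degree $d$ and none elsewhere. Both statements survive any base change $R\to K$, since the complexes consist of finite free $R$-modules in each degree. Thus $A_K$ is regular for every field $K$ over $R$. If $B$ is a domain, then so is $A_K$, as in Corollary \ref{formal}. Now apply Lemma \ref{verygeneral}.

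Kontsevich's star product for a quadratic bracket is graded \cite{K1,K2}, so it gives a formal arc in $S_B$. The last assertion follows as in Corollary \ref{poisson}.
\end{proof}

By \cite{AZ2}, the graded quotients of any of these algebras with a fixed Hilbert function are parametrized by a projective scheme. This applies in particular to their point modules.

\begin{remark}
Theorem \ref{basis} allows mixed characteristic, so it also reaches algebraic values of the parameters. Let a finitely presented graded algebra be defined over a number field. If its defining relations reduce at one prime to those of a commutative algebra, then it is strongly Noetherian.
\end{remark}

\subsection{Coherent sheaves on the fibres}

For the rest of the paper, $B$ is as in Notation \ref{ample} and $A$ is a deformation of $B$ over a Noetherian local ring $R$. Let $K$ be an algebraically closed field over $R$. As $A_K$ is Noetherian, any finite collection of finitely generated modules is defined over a subfield $K'\subset K$ which is finitely generated over the fraction field of the image of $R$.

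There are a complete discrete valuation ring $V$, a local homomorphism $R\to V$ and an $R$-embedding $K'\to\Frac V$. This follows from \cite[7.1.7]{EGA}, unless the image of $R$ is a field, in which case we take $V=K'[[t]]$. Let $t$ be a uniformizer of $V$ and $\kappa$ its residue field.

\begin{definition}
Let $M$ be a finitely generated $A_K$-module with a model $M'$ over $K'$. A {\it lattice} is a finitely generated $A_V$-submodule $\cM$ which spans $M'\otimes\Frac V$. The coherent sheaf $F$ on $X_\kappa$ associated to $\cM/t\cM$ is a {\it specialization} of $M$.
\end{definition}

The modules $M$ and $\cM/t\cM$ have the same Hilbert function. So $M$ has a Hilbert polynomial, namely that of $F$.

\begin{proposition}\label{ext}
If $F,G$ are specializations of $M,N$, then
\[
\dim_K\Ext^i_{\qgr A_K}(M,N)\leq\dim_\kappa\Ext^i_{X_\kappa}(F,G).
\]
In particular these spaces are finite-dimensional and vanish for $i>\dim X$.
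\end{proposition}

\begin{proof}
The left-hand space is the colimit of $\Ext^i_{A_K}(M_{\geq l},N)$ over $l$, as in \cite[Prop.\ 7.2]{AZ1}. Indeed, the inclusions $M_{\geq l}\to M$ are cofinal among the morphisms of bounded complexes which become invertible in the quotient category.

Let $\cM,\cN$ be the lattices. Since $A_V$ is Noetherian, $\cM_{\geq l}$ has a resolution by finite sums of the modules $P_i\otimes V$. Applying $\Hom(-,\cN)$ gives a complex $E_l$ of finite free $V$-modules. Its generic fibre computes $\Ext^i(M_{\geq l},N)$, up to extension of the ground field. Its closed fibre computes
\[
\Ext^i_{B_\kappa}((\cM/t\cM)_{\geq l},\cN/t\cN)_0 ,
\]
which equals $\Ext^i_{X_\kappa}(F,G)$ for $l\gg0$ by \cite[Thm.\ 1]{Sm}. The inequality follows by semicontinuity.
\end{proof}

\subsection{Semistable objects}

Write a Hilbert polynomial of degree $d\geq1$ as $r\,m^d/d!+a\,m^{d-1}/(d-1)!+\dotsb$ and call $a/r$ its {\it slope}. A submodule of $M$ is {\it destabilizing} if its Hilbert polynomial is nonzero and has either smaller degree than that of $M$, or the same degree and larger slope. If there is no such submodule, $M$ is {\it slope semistable}.

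\begin{theorem}\label{bounded}
Let $M$ be a slope semistable $A_K$-module with Hilbert polynomial $p$.
\begin{enumerate}
\item $M$ has a specialization which is a slope semistable sheaf on $X_\kappa$.
\item There is an integer $m_0$, depending only on $X$, $L$ and $p$, such that $M$ is a quotient of $(P_{m_0}\otimes K)^{\oplus p(m_0)}$ in $\qgr A_K$.
\end{enumerate}
\end{theorem}

\begin{proof}
We first check that $M$ stays semistable over any field $K''\supset K$. A destabilizing submodule over $K''$ is defined over a finitely generated $K$-subalgebra $D\subset K''$. By Proposition \ref{genericflat}, after localizing $D$ the quotient by this submodule has projective components. Its fibre at a $K$-point of $D$ then destabilizes $M$, which is impossible.

Taking for $K''$ a common extension of $K$ and $\Frac V$ over $K'$, we see that $M'\otimes\Frac V$ is semistable. Part ({\it i}) now follows from Proposition \ref{semistablereduction} in the appendix.

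Let $\cM$ be a lattice with semistable specialization $F$. Slope semistable sheaves on $X$ with Hilbert polynomial $p$ are bounded \cite[Thm.\ 3.3.7]{HL}. So $F$ is $m_0$-regular for some $m_0$ depending only on $X$, $L$ and $p$.

Consider the complex $E_l$ from the proof of Proposition \ref{ext} for the pair $(P_{m_0}\otimes V,\cM)$. For $l\gg0$ its closed fibre has $\H^1=\H^1(F(m_0))=0$. By Nakayama's lemma $\H^1(E_l)=0$, so $\H^0(E_l)\to\H^0(F(m_0))$ is surjective. Lifting a basis gives a homomorphism
\[
(P_{m_0}\otimes V)_{\geq l}^{\oplus p(m_0)}\to\cM .
\]
It is surjective in high degrees modulo $t$, because $F(m_0)$ is globally generated. Hence it is surjective in high degrees.

Finally, $\Hom$ commutes with field extension, and surjectivity in one sufficiently high degree is an open condition. So such a homomorphism exists over $K$ as well.
\end{proof}

Proposition \ref{ext} and Theorem \ref{bounded} prove part ({\it iii}) of the main theorem.

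\paragraph{Surfaces.}
All smooth projective rational surfaces satisfy our hypotheses. This includes the Hirzebruch surface compactifying $Z_k=\Tot\cO_{\mathbb P^1}(-k)$, to which the torus invariant bivector $zu\,\partial_z\wedge\partial_u$ studied in \cite{BF} extends. By Theorem \ref{bounded}, semistable objects on a noncommutative deformation occur only with Hilbert polynomials which already occur on $X$. For noncommutative planes and rational surfaces, much more precise results on moduli are known \cite{NS,Ra}. The theorem gives boundedness in every dimension.

\medskip
We close with the limits of these results. We do not prove that the exceptional parameters in Theorem \ref{regular} or Corollary \ref{poisson} lie in a single proper subvariety. The Artin--Schelter conjecture for {\it every} member of a component is therefore not settled here. Nor do we decide which deformations admit a coordinate ring when $\H^2(X,\cO_X)\neq0$. Whenever a deformation of $B$ does exist, Theorem \ref{basis}, Proposition \ref{ext} and Theorem \ref{bounded} apply to it unchanged.

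\appendix
\section{Semistable reduction}\label{langton}

We follow the proof of Langton's theorem in \cite[\S2.B]{HL}. The closed fibre of $A_V$ is commutative, so only the last step involves the deformed algebra.

\begin{proposition}\label{semistablereduction}
Let $V$ be as in \S\ref{applications} and let $M$ be a slope semistable module over $A\otimes\Frac V$. Then some lattice in $M$ has a slope semistable specialization.
\end{proposition}

\begin{proof}
Suppose not, and let $d$ be the degree of the Hilbert polynomial of $M$. Starting from any lattice $\cM^0$, we define lattices $\cM^i$ with specializations $F^i$.

If $F^i$ is not pure, let $G^i\subset F^i$ be its largest subsheaf of dimension $<d$. Otherwise let $G^i$ be its maximal destabilizing subsheaf for the slope. In both cases $Q^i=F^i/G^i$ is pure of dimension $d$. Let $\cM^{i+1}$ be the kernel of $\cM^i\to\bigoplus_m\H^0(Q^i(m))$. It contains $t\cM^i$, and there is an exact sequence
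\begin{equation}\label{modification}
0\to Q^i\to F^{i+1}\to G^i\to0 ,
\end{equation}
whose first map is induced by $t$. If $F^i$ is pure, so is $F^{i+1}$. Dropping finitely many terms, we may assume that either all or none of the $F^i$ are pure.

We claim that for large $i$ the map $G^{i+1}\to G^i$ is injective, with cokernel of dimension $\leq d-2$.

If none of the $F^i$ is pure, then $G^{i+1}\cap Q^i=0$ by purity of $Q^i$. The multiplicities of the $G^i$ in dimension $d-1$ are then nonincreasing, so they stabilize. This proves the claim in this case.

If all are pure, every nonzero subsheaf of $Q^i$ has smaller slope than $G^i$. By \eqref{modification} the slopes of the $G^i$ are nonincreasing. They have bounded denominators and exceed the slope of $M$, so they stabilize. From then on $G^{i+1}\cap Q^i=0$, since otherwise $G^{i+1}$ would have smaller slope than $G^i$. The multiplicities then stabilize too, which proves the claim.

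The map $Q^i\to Q^{i+1}$ is therefore injective, with the same cokernel as $G^{i+1}\to G^i$. An ascending chain of pure $d$-dimensional sheaves whose successive quotients have dimension $\leq d-2$ lies in the reflexive hull of its first term, so it stabilizes \cite[\S\S1.1, 2.B]{HL}. After renumbering, all the maps $Q^i\to Q^{i+1}$ are isomorphisms. Write $Q=Q^0$.

Choose $m_1$ such that $\cM^0_m\to\H^0(Q(m))$ is surjective for $m\geq m_1$. For such $m$, the quotients $\cM^i_m/\cM^{i+1}_m$ embed in $\H^0(Q(m))$, compatibly with multiplication by $t$. So the maps
\[
t\colon\cM^i_m/\cM^{i+1}_m\to\cM^{i+1}_m/\cM^{i+2}_m
\]
are bijective for all $i$. Hence $\cM^0_m/\cM^i_m$ is free over $V/t^i$ of rank $\dim\H^0(Q(m))$.

Put $\cN=\bigcap_i\cM^i$. Since $V$ is complete, $\cM^0_m/\cN_m$ is free over $V$ of the same rank. Thus $\cN\otimes\Frac V$ is a submodule of $M$ with the Hilbert polynomial of $G^0$. It is destabilizing, a contradiction.
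\end{proof}

\end{document}
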